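\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{warning}[theorem]{Warning}

\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\id}{\mathrm{id}}
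\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\colim}{colim}

\title{Large condensation and Deligne's theorem\\ for stable $\infty$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend Deligne's classification of symmetric fusion categories to stable $\infty$-categories, assuming neither semisimplicity nor a $t$-structure. Over an algebraically closed field of characteristic zero, we show that a rigid symmetric monoidal $2$-periodic dg category is smooth and proper if and only if it is the category of sheaves on a smooth proper Deligne--Mumford stack with an even periodic structure sheaf. The stack is obtained by condensing a separable commutative algebra, which can be chosen dualizable only in the semisimple case. We deduce a description of the $E_n$-monoidal case for all $n\geq 3$. We also determine when all objects of a finitely generated rigid symmetric monoidal category can be condensed, without assuming smoothness or properness.
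\end{abstract}

\tableofcontents

\section{Introduction}

The particles of a topological order in four or more spacetime dimensions form a symmetric fusion category. By a theorem of Deligne \cite{Deligne} (see also \cite{DR}), such a category consists of representations of a finite group on super vector spaces. In terms of condensation \cite{Kong}, this says two things. There is a separable commutative algebra whose condensation removes every particle except possibly a fermion, and the original category is recovered by gauging a finite dual symmetry. This is the first step in the classification of four-dimensional topological orders \cite{LKW,JF}.

Stockall \cite{Stockall} has extended the formalism of condensation to enriched $\infty$-categories, and to algebras which need not be dualizable. In that setting one may ask the two questions which Deligne's theorem answers for fusion categories: can all particles be condensed, and what is the dual symmetry? For dg categories, the finiteness condition which replaces finite semisimplicity is that of being smooth and proper, and it allows new examples. The derived category of $\mathbb{P}^1$ is smooth, proper, rigid and symmetric monoidal. Its only dualizable separable commutative algebras are products of copies of the unit, so condensation in the fusion-categorical sense does nothing to it.

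Our goal is to answer both questions. We show that all particles can still be condensed by a separable algebra, provided that this algebra is allowed to be non-dualizable. The dual symmetry is an \'etale groupoid, and its quotient is a compact algebraic orbifold. Finite groups are the case of dimension zero.

\subsection{Results}

Let $k$ be an algebraically closed field of characteristic zero, and let $\Lambda=k[u^{\pm1}]$ with $|u|=2$. Modules over $\Lambda$ play the role of super vector spaces, with $\Lambda[1]$ as the fermion. Any dg category over $k$ gives a $\Lambda$-linear one by extension of scalars.

By a \emph{tensor category} we mean a $\Lambda$-linear presentably symmetric monoidal $\infty$-category which is compactly generated, and whose compact objects are exactly the dualizable ones. It is \emph{saturated} if its underlying linear category is smooth and proper. A \emph{periodic orbifold} $\X$ is a smooth separated Deligne--Mumford stack $X$ of finite type over $k$, with a sheaf of commutative $\Lambda$-algebras whose homotopy is $\cO_X[u^{\pm1}]$. The basic example of such a sheaf is $\cO_X\otimes_k\Lambda$.

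\begin{theorem}[\ref{thm:main}]\label{intro:main}
A tensor category $\D$ is saturated if and only if there is a proper periodic orbifold $\X$ and a $\Lambda$-linear symmetric monoidal equivalence
\begin{equation}
\D\simeq\QCoh(\X).
\end{equation}
In this case $\X$ is unique up to equivalence.
\end{theorem}

The orbifold comes from the following condensation.

\begin{theorem}[\ref{thm:atlas}]\label{intro:atlas}
Let $\D$ be a saturated tensor category. There is a separable commutative algebra $A\in\D$ and a smooth $k$-algebra $S$ such that $A\otimes-$ is conservative and
\begin{equation}
\Mod_A(\D)\simeq\Mod_{S\otimes_k\Lambda}
\end{equation}
as tensor categories.
\end{theorem}

Non-dualizable algebras cannot be avoided here.

\begin{corollary}[\ref{cor:finiteetale}, \ref{cor:fusion}]
Dualizable separable commutative algebras in $\D$ correspond to finite \'etale covers of $X$. The algebra of Theorem \ref{intro:atlas} can be chosen dualizable if and only if $\D$ is a finite product of representation categories of finite groups.
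\end{corollary}

Particles in spacetime dimension $n+1$ form an $E_n$-monoidal category. For $\infty$-categories this is weaker than being symmetric, even when $n\geq3$. No new tensor products occur, however.

\begin{corollary}[\ref{cor:En}]
Let $n\geq3$. Every saturated rigid $E_n$-monoidal $\Lambda$-linear category is equivalent to $\QCoh(\X)$ for a proper periodic orbifold $\X$. The equivalence preserves the unit and the tensor product functor, and is symmetric monoidal on homotopy categories.
\end{corollary}

Finally, the first step of the proof does not need saturation. It therefore also applies to continuous symmetries, such as representations of algebraic groups and supergroups.

\begin{theorem}[\ref{thm:schur}]\label{intro:schur}
Let $\D$ be a finitely generated tensor category. The following are equivalent.
\begin{itemize}
\item Every compact object of $\D$ is annihilated by a Schur functor.
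\item There is a commutative algebra $A\in\D$ such that $A\otimes-$ is conservative and $\Mod_A(\D)$ is generated by its unit.
\end{itemize}
\end{theorem}

Derived Tannaka duality \cite[Chapter 9]{SAG}, \cite{BH} recovers a given stack from its category of sheaves. The results known to us which produce a stack from an abstract category assume either a $t$-structure \cite[Chapter 9]{SAG} or generators which behave like vector bundles \cite{Iwanari}. Theorem \ref{intro:main} assumes neither. It is closest in spirit to the theorem of To\"en and Vaqui\'e that a compact complex manifold is algebraizable if and only if its dg category of perfect complexes is saturated \cite{TV08}. There the space is given in advance. The easy direction of Theorem \ref{intro:main} is known for ordinary stacks \cite{BLS}.

Several ideas in the proof come from elsewhere. Theorem \ref{intro:schur} adapts Deligne's splitting argument \cite[Section 2]{Deligne}, to which we add conservativity. Residue fields of rational commutative ring spectra were constructed in \cite{Mathew,BSY}. The relation between separable algebras and \'etale maps is studied in \cite{Balmer,Neeman}, and our descent argument follows \cite{MM}. The main new step is the algebraization in Section \ref{sec:algebraization}. A commutative algebra involves infinitely many coherences, so Artin approximation does not directly apply to it. We approximate only its image in the homotopy category, prove that the approximation is separable, and restore the coherences by a theorem of Ramzi \cite{Ramzi}.

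\subsection{Future work}

We do not treat the braided case $n=2$, since Section \ref{sec:schur} depends on the action of the symmetric groups. A structure theorem in that case would have to include both braided fusion categories and the categories of Theorem \ref{intro:main}, and we would like to know whether every example is assembled from these. In characteristic $p\geq5$ the Verlinde categories \cite{Ostrik} show that Theorem \ref{intro:main} fails as stated.

\subsection{Structure of the paper}

Section \ref{sec:background} fixes definitions and collects the facts we use about tensor categories, separable algebras and periodic orbifolds. Section \ref{sec:condensation} proves Theorem \ref{intro:schur}, and deduces Theorem \ref{intro:main} and its corollaries from Theorem \ref{intro:atlas}. Section \ref{sec:construction} proves Theorem \ref{intro:atlas}. It uses only Sections \ref{sec:background} and \ref{sec:schur}.

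\subsection{Conventions}

Categories are $\infty$-categories, and $h\D$ is the homotopy category of $\D$. A \emph{commutative algebra} is an $E_\infty$-algebra. A \emph{homotopy algebra} in $\D$ is a commutative algebra in $h\D$. The letters $S,P,O,K$ denote ordinary commutative $k$-algebras. We put $\Lambda_S=S\otimes_k\Lambda$, and write $\otimes_S$ for the derived tensor product over $\Lambda_S$. A $\Lambda$-module is \emph{even} if its $\pi_1$ vanishes. We write $\Rep(G)$ for the category of representations of a finite group $G$ in $\Mod_\Lambda$.

\section{Categorical background}\label{sec:background}

\subsection{Tensor categories}

Let $\D$ be a tensor category, and let $\Gamma=\mathrm{Hom}(\one,-):\D\to\Mod_\Lambda$. This functor is lax symmetric monoidal and preserves colimits. The \emph{condensate} of a commutative algebra $A\in\D$ is the Eilenberg--Moore object $\Mod_A(\D)$ of the monad $A\otimes-$. It is again a tensor category.

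\begin{definition}\hfill
\begin{itemize}
\item A family of objects $M_i$ is \emph{faithful} if the functors $M_i\otimes-$ are jointly conservative.
\item A commutative algebra $A$ is \emph{total} if $\Mod_A(\D)$ is generated by its unit.
\item A \emph{point} of $\D$ over a commutative $\Lambda$-algebra $R$ is a $\Lambda$-linear, colimit preserving, symmetric monoidal functor $x:\D\to\Mod_R$. It is \emph{geometric} if $R=\Lambda_K$ for an algebraically closed field $K$.
\end{itemize}
\end{definition}

If $A$ is total, then $\Gamma:\Mod_A(\D)\to\Mod_{\Gamma(A)}$ is a symmetric monoidal equivalence \cite[Proposition 7.1.2.7]{HA}, so $\Gamma(A\otimes-)$ is a point. Conversely, let $x$ be a point over $R$. Its right adjoint $x_*$ is conservative, preserves colimits and satisfies the projection formula. Hence $B_x:=x_*R$ is a total algebra, and $x\simeq\Gamma(B_x\otimes-)$ \cite[Proposition 5.29]{MNN}.

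\begin{remark}\label{rmk:conerve}
Let $A$ be total and put $R^n=\Gamma(A^{\otimes(n+1)})$. Since $\Gamma$ is a symmetric monoidal equivalence on $A$-modules, $R^\bullet$ is a cogroupoid in commutative $\Lambda$-algebras, and $\Mod_{A^{\otimes(n+1)}}(\D)\simeq\Mod_{R^n}$. For $M\in\D$, the cosimplicial $R^\bullet$-module $\Gamma(A^{\otimes(\bullet+1)}\otimes M)$ is cartesian.

We will also use the following standard fact, for an arbitrary commutative algebra $A$. If $N^\bullet$ is a cartesian module over $A^{\otimes(\bullet+1)}$, then $A\otimes N^\bullet\simeq N^{\bullet+1}$ is split, with totalization $N^0$.
\end{remark}

\begin{notation}\label{not:limit}
Let $\D_S$ be the category of $\Lambda_S$-modules in $\D$. If $S=\colim S_i$ is a filtered colimit, then the category of compact objects of $\D_S$ is the colimit of those of the $\D_{S_i}$. So a finite collection of compact objects, morphisms, and equations in the homotopy category descends to some $S_i$, and so does the invertibility of a morphism. We call this \emph{spreading out}.
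\end{notation}

\begin{definition}[\cite{TV07}, {\cite[Chapter 11]{SAG}}]
A compactly generated $\Lambda$-linear category is \emph{proper} if the mapping objects between compact objects are perfect $\Lambda$-modules. It is \emph{smooth} if its diagonal bimodule is compact, and \emph{saturated} if it is smooth and proper.
\end{definition}

A smooth category has a single compact generator, which we always denote by $E$. For a tensor category, the diagonal bimodule is the image of $\one$ under the right adjoint of the product $\D\otimes_\Lambda\D\to\D$. If $\D$ is saturated and $K$ is a field, then $\D_K$ is saturated over $\Lambda_K$.

\begin{warning}
Saturation says that the underlying linear category of $\D$ is fully dualizable. We do not assume that $\D$ is fully dualizable in a higher Morita category, which is the kind of condition studied in \cite{BV,SSS}.
\end{warning}

\begin{lemma}\label{lem:compact}
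Let $\D$ be a saturated tensor category.
\begin{enumerate}
\item If $M\in\D_S$ is compact, then $\Gamma(M)$ is a perfect $\Lambda_S$-module. In particular, if $M'\in\D_{S'}$ is also compact, then $\Gamma(M\otimes M')$ is perfect over $\Lambda_{S\otimes_kS'}$.
\item If $x$ is a point over $\Lambda_S$, then $B_x$ is compact in $\D_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), it suffices to take $M=E\otimes\Lambda_S$, where the claim is properness. For (2), smoothness implies that any $M\in\D_S$ lies in the thick subcategory generated by $E\otimes\mathrm{Hom}(E,M)$. The $\Lambda_S$-module $\mathrm{Hom}(E,B_x)=x(E)^\vee$ is perfect.
\end{proof}

\subsection{Even and separable algebras}

We use three standard facts about even algebras.
\begin{itemize}
\item[(E1)] If $S$ is Noetherian, a perfect $\Lambda_S$-module has finitely generated homotopy groups. If $S$ is moreover regular of finite dimension, the converse holds.
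\item[(E2)] If $R$ is an even commutative $\Lambda$-algebra and $S=\pi_0R$ is smooth over $k$ or a field, then $R\simeq\Lambda_S$. Indeed, the cotangent complex of $S$ is a projective module, so the identity of $S$ lifts along the Postnikov tower of $\tau_{\geq0}R$.
\item[(E3)] The functor $\pi_0$ identifies \'etale $R$-algebras with \'etale $\pi_0R$-algebras \cite[Theorem 7.5.0.6]{HA}.
\end{itemize}

A homotopy algebra $A$ is \emph{separable} if the multiplication $A\otimes A\to A$ has a bimodule section in the homotopy category. A commutative algebra is separable if its underlying homotopy algebra is. We do not require $A$ to be dualizable.

\begin{theorem}[\cite{Ramzi}]\label{thm:ramzi}
Let $\D$ be a stable presentably symmetric monoidal category. Every separable commutative algebra in $h\D$ underlies a commutative algebra in $\D$.
\end{theorem}

\begin{lemma}\label{lem:etale}
Let $P$ be a smooth algebra over a field extension of $k$. Let $T$ be a homotopy algebra in $\Mod_{\Lambda_P}$ such that $\pi_0T$ is a finitely generated $P$-algebra and $\pi_1T$ is a finitely generated $\pi_0T$-module.
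\begin{enumerate}
\item Let $q\in\Spec P$ be a closed point such that $T\otimes_P\kappa(q)$ is separable over $\Lambda_{\kappa(q)}$. Then, at every point of $\Spec\pi_0T$ above $q$, the module $\pi_1T$ vanishes and $\pi_0T$ is \'etale over $P$.
\item If this holds for every closed point $q$, then $T$ is even and $\pi_0T$ is \'etale over $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homotopy of $T\otimes_P\kappa(q)$ is a separable commutative superalgebra over a field, so it has no nonzero nilpotent homogeneous ideals. Odd elements square to zero, and therefore vanish. Thus it is an ordinary finite \'etale algebra.

After localizing $P$, the ideal of $q$ is generated by a regular sequence $t_1,\dots,t_d$. Put $T_j=T\otimes_PP/(t_1,\dots,t_j)$. The long exact sequences of
\begin{equation}
T_{j-1}\xrightarrow{t_j}T_{j-1}\to T_j
\end{equation}
consist of finitely generated $\pi_0T$-modules. Localize them at a prime above $q$. Since $(\pi_1T_{j-1})/t_j$ injects into $\pi_1T_j$ and $\pi_1T_d=0$, Nakayama's lemma and descending induction show that all $\pi_1T_j$ vanish. It follows that $t_1,\dots,t_d$ is a regular sequence on the local ring of $\pi_0T$, with quotient a finite extension of $\kappa(q)$. By the local criterion for flatness, $\pi_0T$ is flat and unramified at this prime. This proves (1). Part (2) follows, since closed points of $\Spec\pi_0T$ lie above closed points of $\Spec P$.
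\end{proof}

\subsection{Periodic orbifolds}

\begin{definition}
A \emph{periodic orbifold} $\X=(X,\cO)$ consists of a smooth separated Deligne--Mumford stack $X$ of finite type over $k$, and a sheaf $\cO$ of commutative $\Lambda$-algebras on its affine \'etale site, with natural identifications $\pi_*\cO(\Spec S)=S[u^{\pm1}]$. It is \emph{proper} if $X$ is. We put $\QCoh(\X)=\lim_U\Mod_{\cO(U)}$, where $U$ runs over this site.
\end{definition}

We allow $X$ to be disconnected and to have generic stabilizers. These are even periodic derived stacks in the sense of \cite{MM}. If $U_\bullet$ is the \v{C}ech nerve of an affine \'etale cover, then each $U_n$ is affine and $\QCoh(\X)\simeq\Tot\Mod_{\cO(U_\bullet)}$.

\begin{lemma}\label{lem:cohomology}
The global sections functor on $\QCoh(\X)$ preserves direct sums. If $\X$ is proper, it takes dualizable objects to perfect $\Lambda$-modules.
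\end{lemma}

\begin{proof}
Consider the descent spectral sequence $H^s(X,\pi_tN)\Rightarrow\pi_{t-s}\Gamma(\X,N)$. In characteristic zero, pushforward to the coarse space is exact on quasi-coherent sheaves, so $X$ has finite quasi-coherent cohomological dimension. The spectral sequence therefore has a vanishing line independent of $N$, and its $E_2$-page commutes with sums. If $N$ is dualizable, its homotopy sheaves are coherent. When $X$ is proper they have finite-dimensional cohomology.
\end{proof}

\section{Condensation of all particles}\label{sec:condensation}

\subsection{Total algebras}\label{sec:schur}

For an object $M$ of a tensor category, write $M^{\otimes n}\simeq\bigoplus_\lambda V_\lambda\otimes\mathbb{S}_\lambda M$, where $V_\lambda$ runs over the irreducible representations of the symmetric group. We call $M$ \emph{Schur-finite} if $\mathbb{S}_\lambda M=0$ for some $\lambda$, and \emph{free of rank $r$} if it is a sum of $r$ shifts of the unit. A tensor category is \emph{finitely generated} if it is generated by the objects $M^{\otimes a}\otimes(M^\vee)^{\otimes b}$ for a single compact object $M$.

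\begin{lemma}\label{lem:growth}
Every compact object $M$ of a saturated tensor category is Schur-finite.
\end{lemma}

\begin{proof}
For compact $N$, let $\ell(N)$ be the rank of the $\Lambda$-module $\mathrm{Hom}(E,N)$. It is finite, and it is positive unless $N=0$. The object $E\otimes M^\vee$ is a retract of an iterated extension of $c$ shifts of $E$, for some $c$. Hence $\ell(M\otimes N)\leq c\,\ell(N)$, and $\ell(M^{\otimes n})\leq c^n\ell(\one)$. If no $\mathbb{S}_\lambda M$ vanished, we would have $\ell(M^{\otimes n})\geq\sum_\lambda\dim V_\lambda\geq\sqrt{n!}$ for all $n$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $M$ be a compact object of a tensor category. There is a faithful family of commutative algebras $B^0,B^+,B^-$ such that $B^0\otimes M=0$, and the $B^\pm$-module $B^\pm\otimes M$ has a free summand of rank one.
\end{lemma}

\begin{proof}
Let $B^0$ be the idempotent algebra of the localization which kills the localizing ideal generated by $M$. If $I\otimes M=0$, then $I\simeq I\otimes B^0$. Let
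\begin{equation}
B^+=\Sym(M\oplus M^\vee)[\delta^{-1}],
\end{equation}
where $\delta:\one\to M\otimes M^\vee$ is the coevaluation. The maps $M\to B^+$ and $M^\vee\to B^+$ give module maps $B^+\to B^+\otimes M\to B^+$ whose composite is the unit $\delta$. This gives the required summand. Define $B^-$ in the same way from $M[1]$.

It remains to show that $I\otimes B^+=I\otimes B^-=0$ implies $I\otimes M=0$. Let $\phi:N\to I$ be a map from a compact object. As $I\otimes B^+=0$, we have $\phi\otimes\delta^a=0$ for some $a\geq1$. Now $\delta^a$ lands in the summand $\Sym^aM\otimes\Sym^aM^\vee$, where it is a nonzero multiple of the coevaluation of $\Sym^aM$. Hence $\phi\otimes\id_{\Sym^aM}=0$. Using $B^-$, we find in the same way that $\phi\otimes\id_{\Alt^bM}=0$ for some $b\geq1$, where $\Alt^b$ is the exterior power.

The objects $Y$ with $\phi\otimes\id_Y=0$ are closed under finite sums, retracts, and tensor products with arbitrary objects. Every partition $\lambda$ of $n=ab$ has a row of length at least $a$ or a column of length at least $b$. So $\mathbb{S}_\lambda M$ is a retract of $\Sym^aM\otimes M^{\otimes(n-a)}$ or of $\Alt^bM\otimes M^{\otimes(n-b)}$. Therefore $\phi\otimes\id_{M^{\otimes n}}=0$. Since $M$ is a retract of $M^{\otimes n}\otimes(M^\vee)^{\otimes(n-1)}$, we get $\phi\otimes\id_M=0$.

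Finally, $I$ is a filtered colimit of compact objects. Every map from a compact object to $I\otimes M$ therefore factors through some $\phi\otimes\id_M$, and so vanishes. Thus $I\otimes M=0$.
\end{proof}

\begin{theorem}\label{thm:schur}
A finitely generated tensor category $\D$ has a faithful total algebra if and only if its compact objects are Schur-finite. In particular, every saturated tensor category has a faithful total algebra.
\end{theorem}

\begin{proof}
Let $M$ generate $\D$, and suppose that $\mathbb{S}_\lambda M=0$. We claim that for each $r\geq0$ there is a finite faithful family of commutative algebras, over each of which $M$ either becomes free of finite rank or acquires a free summand of rank $r$. For $r=0$ take $\{\one\}$. For the inductive step, let $B$ be an algebra of the second kind, and apply Lemma \ref{lem:split} in $\Mod_B(\D)$ to a complement of the free summand.

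Take $r=|\lambda|$. The functor $\mathbb{S}_\lambda$ is nonzero on every super vector space of total dimension $|\lambda|$. So, over an algebra of the second kind, $\mathbb{S}_\lambda M=0$ has a shift of the unit as a summand, and the algebra is zero. The remaining algebras are total because $M$ generates $\D$. Their product is faithful and total.

Conversely, a faithful total algebra gives a conservative point $\D\to\Mod_R$. It suffices to show that perfect $R$-modules are Schur-finite. Schur-finite objects are closed under shifts, retracts and finite sums \cite[Section 1]{Deligne}. They are also closed under extensions: if $N$ is an extension of $N''$ by $N'$, then $\mathbb{S}_\lambda N$ has a finite filtration with associated graded $\mathbb{S}_\lambda(N'\oplus N'')$. Since $R$ is Schur-finite, so is every perfect module.

The last statement follows from Lemma \ref{lem:growth}.
\end{proof}

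\subsection{The dual symmetry}\label{sec:dual}

In the rest of this subsection, except in Theorem \ref{thm:main}, $\D$ is a saturated tensor category.

\begin{definition}\label{def:chart}
A \emph{chart} of $\D$ is a separable total commutative algebra $A$ such that $\Gamma(A)\simeq\Lambda_S$ for a smooth $k$-algebra $S$. An \emph{atlas} is a faithful chart.
\end{definition}

Finite products of charts are charts. Theorem \ref{thm:atlas} will show that an atlas exists.

\begin{construction}\label{con:stack}
Let $A$ be an atlas and $R^\bullet=\Gamma(A^{\otimes(\bullet+1)})$, so that $R^0\simeq\Lambda_S$. By Lemma \ref{lem:compact}, $R^1$ is perfect over $\Lambda_{S\otimes_kS}$. Under either coface map it is a separable $R^0$-algebra, since it is the image of $A$ under the point $\Gamma(A\otimes-)$. By Lemma \ref{lem:etale}, $R^1$ is even and $\pi_0R^1$ is \'etale over $S$.

Remark \ref{rmk:conerve} now shows that each $R^n$ is even, and that $U_\bullet=\Spec\pi_0R^\bullet$ is an \'etale groupoid in smooth affine schemes. The map $U_1\to U_0\times U_0$ is finite by (E1). So the quotient $X$ is a smooth separated Deligne--Mumford stack of finite type. By (E3), each $R^n$ defines a sheaf of commutative $\Lambda$-algebras on the \'etale site of $U_n$. These sheaves are compatible with pullback, and descend to $X$. We denote the resulting periodic orbifold by $\X_A$. By construction,
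\begin{equation}
\QCoh(\X_A)\simeq\Tot\Mod_{R^\bullet}\simeq\Tot\Mod_{A^{\otimes(\bullet+1)}}(\D).
\end{equation}
\end{construction}

The groupoid $U_\bullet$ is the dual symmetry of the condensate. Gauging it reverses the condensation.

\begin{proposition}\label{prop:descent}
The functor $f^*:\D\to\QCoh(\X_A)$, given by $M\mapsto A^{\otimes(\bullet+1)}\otimes M$, is an equivalence.
\end{proposition}

\begin{proof}
The right adjoint $f_*$ sends a cartesian module $N^\bullet$ to $\Tot N^\bullet$. For $M\in\D$, consider the map
\begin{equation}
M\otimes\Tot N^\bullet\to\Tot(M\otimes N^\bullet).
\end{equation}
It is an equivalence when $M$ is dualizable. Both sides are exact in $M$ and preserve sums. For the right side, this follows from Lemma \ref{lem:cohomology} after applying $\mathrm{Hom}(E,-)$. So the map is an equivalence for every $M$.

Taking $M=A$, Remark \ref{rmk:conerve} gives $A\otimes f_*N^\bullet\simeq N^0$. Hence the counit $f^*f_*\to\id$ is an equivalence. Since $A$ is faithful, $f^*$ is conservative, and the unit is an equivalence as well.
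\end{proof}

\begin{proposition}\label{prop:proper}
The stack $X$ is proper.
\end{proposition}

\begin{proof}
We check the valuative criterion \cite[Theorem 4.19]{DM}. Let $O$ be a complete discrete valuation ring over $k$ with fraction field $K$, and let $\xi\in X(K)$. Suppose that $\xi$ does not extend over the valuation ring of any finite extension of $K$. After a finite extension, $\xi$ comes from a map $S\to K$. Regard $M=A\otimes_SK$ as an object of $\D_O$. Then $\Gamma(M)\simeq\Lambda_K$.

The module $\Gamma(A\otimes M)\simeq R^1\otimes_SK$ is even. Its $\pi_0$ is the ring of functions on $U_0\times_X\Spec K$, which is a finite product of finite extensions $K_j$ of $K$. Let $O_j\subset K_j$ be the valuation ring, which is finite over $O$. By our assumption on $\xi$, the map $S\to K_j$ given by the projection to $U_0$ does not land in $O_j$. So its image and $O_j$ together generate $K_j$ as a ring, and $K_j$ is a finite module over $S\otimes_kO$. By (E1), $\Gamma(A\otimes M)$ is perfect over $\Lambda_{S\otimes_kO}$.

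Proposition \ref{prop:descent} gives $\D_O\simeq\Tot\Mod_{R^\bullet\otimes_kO}$, and dualizability in a totalization is detected in degree zero. Thus $M$ is dualizable in $\D_O$, and hence compact. By Lemma \ref{lem:compact}, $K$ is a finite $O$-module. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
A tensor category $\D$ is saturated if and only if $\D\simeq\QCoh(\X)$ as tensor categories, for a proper periodic orbifold $\X$. In this case $\X$ is unique up to equivalence.
\end{theorem}

\begin{proof}
If $\D$ is saturated, take an atlas $A$ as in Theorem \ref{thm:atlas} and apply Propositions \ref{prop:descent} and \ref{prop:proper}.

Conversely, suppose that $\D\simeq\QCoh(\X)$ with $\X$ proper, and let $p:U\to X$ be an affine \'etale cover. Then $\D$ is proper by Lemma \ref{lem:cohomology}. Tensoring with a compactly generated category commutes with limits, so $\D\otimes_\Lambda\D\simeq\QCoh(\X\times\X)$. The diagonal bimodule restricts on $U\times U$ to $\cO(U\times_XU)$. This is perfect by (E1), because $X$ is smooth and has finite diagonal. So the diagonal bimodule is dualizable, hence compact, and $\D$ is smooth.

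For uniqueness, note that $p$ is affine and that $U$ is open and closed in $U\times_XU$. It follows that $p_*\cO$ is an atlas, and that Construction \ref{con:stack} applied to it returns $\X$. So it suffices to compare two atlases $A$ and $A'$. The orbifold $\X_A$ is open in $\X_{A\times A'}$. If $y$ is a closed point of $\Spec\pi_0\Gamma(A')$, then the fiber of $A'$ at $y$ is nonzero, so it remains nonzero after tensoring with $A$. Hence $y$ maps into $\X_A$, and $\X_A=\X_{A\times A'}$. By symmetry, $\X_A\simeq\X_{A'}$.
\end{proof}

\subsection{Dualizable condensations}

Let $\D\simeq\QCoh(\X)$ be a saturated tensor category.

\begin{corollary}\label{cor:finiteetale}
The category of dualizable separable commutative algebras in $\D$ is opposite to the category of finite \'etale morphisms to $X$.
\end{corollary}

\begin{proof}
Over each affine \'etale $U\to X$, such an algebra is a finite \'etale $\cO(U)$-algebra by Lemma \ref{lem:etale}. Conversely, the algebra of a finite \'etale cover is locally perfect, and the diagonal of the cover gives a separability idempotent. The result follows from (E3) and descent.
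\end{proof}

\begin{corollary}\label{cor:fusion}
The following are equivalent.
\begin{enumerate}
\item $\D$ has a dualizable atlas.
\item $X$ is a finite disjoint union of classifying stacks of finite groups $G_i$.
\item $\D\simeq\prod_i\Rep(G_i)$ for finitely many finite groups $G_i$.
\end{enumerate}
They hold, with a single group, if $\D\neq0$ and tensor products of nonzero compact objects are nonzero.
\end{corollary}

\begin{proof}
If an atlas $A$ is dualizable, then $\pi_0\Gamma(A)$ is finite-dimensional. So $X$ has dimension zero, and (1) implies (2). If (2) holds, then all sections of $\cO$ over affines are \'etale over $\Lambda$. By (E3) we get $\cO\simeq\cO_X\otimes_k\Lambda$, which gives (3). If (3) holds, the algebras of functions on the $G_i$ form a dualizable atlas.

Non-isomorphic $k$-points $y,z$ of $X$ give nonzero compact objects $B_y,B_z$ with $B_y\otimes B_z=0$. Under the last hypothesis, $X$ therefore has a single point.
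\end{proof}

\subsection{$E_n$-monoidal categories}

The use of formality to compare $E_n$-monoidal and symmetric monoidal linear categories is familiar from deformation quantization \cite{Toen}. We need the rational formality of $E_3$ as an operad in spaces, including its nullary operation \cite{FW}, \cite[Part II]{Fresse}. It gives a map of operads $E_3\to\mathcal{Q}$ which is a rationalization in each arity, where $\mathcal{Q}$ is the Sullivan realization of the cohomology $H^*(E_3;\mathbb{Q})$. The projection $H^*\to H^0$ then induces a map of operads $E_\infty\to\mathcal{Q}$.

\begin{corollary}\label{cor:En}
Let $n\geq3$, and let $\D$ be a saturated $\Lambda$-linear presentably $E_n$-monoidal category whose compact objects are exactly the dualizable ones. There is a proper periodic orbifold $\X$ and a $\Lambda$-linear equivalence $\D\simeq\QCoh(\X)$ which preserves the unit and the tensor product functor, and is symmetric monoidal on homotopy categories.
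\end{corollary}

\begin{proof}
We may assume that $n=3$. Let $\mathcal{E}(r)$ be the space of $\Lambda$-linear functors $\D^{\otimes r}\to\D$ which preserve colimits and compact objects. The monoidal structure is a map of one-colored operads $E_3\to\mathcal{E}$.

For $i\geq2$, the groups $\pi_i\mathcal{E}(r)$ are rational vector spaces, since they are homotopy groups of $\Lambda$-modules of natural transformations. So $\Map(-,\mathcal{E}(r))$ inverts rational equivalences of simply connected spaces. The spaces $E_3(r)$ are simply connected. One-colored operads embed fully faithfully into presheaves on the category of finitely generated free operads, and the values of these presheaves are finite products of spaces of operations. Writing mapping spaces of presheaves as ends, we conclude that
\begin{equation}
\Map(\mathcal{Q},\mathcal{E})\to\Map(E_3,\mathcal{E})
\end{equation}
is an equivalence. We obtain a map $E_\infty\to\mathcal{Q}\to\mathcal{E}$, that is, a symmetric monoidal structure on $\D$.

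The fundamental groupoids of $E_3(r)$, $\mathcal{Q}(r)$ and $E_\infty(r)$ are all contractible. Hence the new structure has the same unit and tensor product functor as the old one, and induces the same symmetric monoidal structure on $h\D$. In particular it has the same dualizable objects. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Construction of the atlas}\label{sec:construction}

Throughout this section, $\D$ is a saturated tensor category. We first show that a family of charts which meets every geometric point has a finite faithful subfamily. We then construct the formal neighborhood of a geometric point, and approximate it by a chart.

\subsection{Geometric points}

For a commutative $\Lambda$-algebra $R$ and $a\in\pi_nR$, put $R/\!/a=R\otimes_{\Sym(\Lambda[n])}\Lambda$. A \emph{finite cell algebra} is one obtained from $\Lambda$ by finitely many such operations. Every commutative $\Lambda$-algebra is a filtered colimit of finite cell algebras, by the small object argument. The next lemma is known \cite{Mathew,BSY}, and we recall its proof.

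\begin{lemma}\label{lem:fields}
Every nonzero commutative $\Lambda$-algebra $R$ maps to $\Lambda_K$ for some algebraically closed field $K$.
\end{lemma}

\begin{proof}
If $a\in\pi_nR$ is not invertible, then $R/\!/a\neq0$. Indeed, for even $n$ it is the cofiber of $a$. For odd $n$ we have $\Sym(\Lambda[n])=\Lambda\oplus\Lambda[n]$, so $R$ is an extension of two shifts of $R/\!/a$. Filtered colimits of nonzero algebras are nonzero. By transfinite iteration, $R$ therefore maps to a nonzero algebra in which every homogeneous element is zero or invertible. This algebra is even and its $\pi_0$ is a field. Apply (E2) and pass to an algebraic closure.
\end{proof}

\begin{lemma}\label{lem:complement}
Let $R$ be a commutative $\Lambda$-algebra, $S$ a finitely generated $k$-algebra, and $T$ a perfect $R\otimes_kS$-module. There is a commutative $R$-algebra $Y$ such that $Y\otimes_RT=0$ and $\{T,Y\}$ is a faithful family in $\Mod_R$.
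\end{lemma}

\begin{proof}
Call a finite family of commutative $R$-algebras a \emph{cover} if $R$ lies in the localizing subcategory that they generate. Covers are faithful, and are stable under base change and composition.

We claim that a finite cell algebra has a cover by algebras $\Lambda_P$, where each $P$ is a finitely generated domain. By induction on the number of cells, it suffices to treat $\Lambda_P/\!/a$. If $a$ has odd degree, then $a=0$ and this algebra is $\Lambda_{P[z]}$. If $a$ has even degree, we may assume that $a\in P$. The algebra is then $\Lambda\otimes_kQ$, where $Q$ is the Koszul algebra of $a$ over $P$. The Postnikov filtration of $Q$ and prime filtrations of its two homotopy groups show that $Q$ is an iterated extension of shifts of finitely many domains $\pi_0Q/\mathfrak{p}$. This proves the claim.

The module $T$ descends to a perfect $R_0\otimes_kS$-module $T_0$, for some finite cell algebra $R_0\to R$. Choose a cover $\{\Lambda_{P_j}\}$ of $R_0$ as in the claim. The homotopy groups of $T_0\otimes_{R_0}\Lambda_{P_j}$ are finite modules over $P_j\otimes_kS$. By generic freeness, they become free over $P_j[f^{-1}]$ for some $f\neq0$. The algebras $\Lambda_{P_j[f^{-1}]}$ and $\Lambda_{P_j}/\!/f$ cover $\Lambda_{P_j}$. By Noetherian induction, we may therefore refine the cover so that all these homotopy groups are free over $P_j$.

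Put $Q_j=\Lambda_{P_j}\otimes_{R_0}R$. These algebras cover $R$, and $T\otimes_RQ_j$ is a direct sum of shifts of $Q_j$. Let $Y$ be the product of those $Q_j$ for which this sum is empty. Then $Y\otimes_RT=0$. A module killed by both $T$ and $Y$ is killed by every $Q_j$, and so vanishes.
\end{proof}

\begin{proposition}\label{prop:finitecover}
Let $\{M_i\}$ be a set of objects of $\D$, where $M_i$ underlies a compact object of $\D_{S_i}$ for a finitely generated $k$-algebra $S_i$. Suppose that for every geometric point $x$ there is an $i$ with $x(M_i)\neq0$. Then some finite subfamily is faithful.
\end{proposition}

\begin{proof}
Theorem \ref{thm:schur} gives a conservative point $y:\D\to\Mod_R$. The module $T_i=y(M_i)$ is perfect over $R\otimes_kS_i$. Choose $Y_i$ for it as in Lemma \ref{lem:complement}.

If the tensor product of all the $Y_i$ over $R$ were nonzero, Lemma \ref{lem:fields} would give a geometric point which kills every $M_i$. So it is zero, and therefore $Y_{i_1}\otimes_R\dots\otimes_RY_{i_r}=0$ for finitely many indices. Suppose that a nonzero $R$-module $N$ is killed by $T_{i_1},\dots,T_{i_r}$. Then $N\otimes_RY_{i_1}$ is nonzero and is killed by the same modules. Continuing in this way gives $N\otimes_RY_{i_1}\otimes_R\dots\otimes_RY_{i_r}\neq0$, a contradiction. Hence $T_{i_1},\dots,T_{i_r}$ is faithful. As $y$ is conservative, so is the family $M_{i_1},\dots,M_{i_r}$.
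\end{proof}

\subsection{The formal neighborhood of a point}

\begin{proposition}\label{prop:formal}
Let $x$ be a point of $\D$ over $\Lambda$. There are integers $d\geq0$ and $m\geq1$, and a point $\hat x$ over $\Lambda_O$ with $O=k[[t_1,\dots,t_d]]$, such that
\begin{enumerate}
\item $\hat x\otimes_Ok\simeq x$;
\item $\hat x(B_x)\simeq(\Lambda_O/(t_1,\dots,t_d))^m$ as commutative $\Lambda_O$-algebras.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $B=B_x$ and $H^\bullet=\Gamma(B^{\otimes(\bullet+1)})$. By Remark \ref{rmk:conerve}, $H^\bullet$ is a cogroup, with $H^0=\Lambda$ and $H^n\simeq(H^1)^{\otimes n}$. By Lemma \ref{lem:compact}, $H^1$ is perfect. So $\pi_0H^1\oplus\pi_1H^1$ is the ring of functions on a finite supergroup scheme $\mathbb{G}$ over $k$. By Kostant's structure theorem \cite[Theorem 3.3]{Kostant}, the ring of functions on the identity component $\mathbb{G}_e$ is an exterior algebra on odd primitive elements $v_1,\dots,v_d$. Let $m$ be the number of components of $\mathbb{G}$.

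Let $H^n_e$ be the local factor of $H^n$ at the augmentation $H^n\to H^0$. The cosimplicial operators preserve augmentations, so $H^\bullet_e$ is again a cogroup. The $E_2$-page of the spectral sequence for $\Tot H^\bullet_e$ is the cohomology of $\mathbb{G}_e$. It is a polynomial algebra over $\pi_*\Lambda$ on the classes $v_i$, which have filtration $1$ and total degree $0$. Being even, the spectral sequence collapses. Choose elements $t_i\in\pi_0\Tot H^\bullet_e$ detected by the $v_i$.

Since $\Lambda[t]=\Lambda[t_1,\dots,t_d]$ is a free commutative algebra, these elements make $H^\bullet_e$ a cosimplicial $\Lambda[t]$-algebra. The $t_i$ vanish in $H^0_e=\Lambda$. We get a map from the \v{C}ech conerve of $\Lambda[t]\to\Lambda$,
\begin{equation}\label{eq:conerve}
\Lambda^{\otimes_{\Lambda[t]}(\bullet+1)}\to H^\bullet_e.
\end{equation}
In cosimplicial degree $1$, the source is an exterior algebra on the classes which detect the $t_i$ in its own spectral sequence. By naturality, these classes map to the $v_i$. So \eqref{eq:conerve} is an equivalence in degree $1$, and hence in every degree.

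For compact $M$, define
\begin{equation}
M^\bullet=\Gamma(B^{\otimes(\bullet+1)}\otimes M)\otimes_{H^\bullet}H^\bullet_e,\qquad \hat x(M)=\Tot M^\bullet.
\end{equation}
Then $\hat x$ is exact, $\Lambda$-linear and lax symmetric monoidal. Its values are $(t)$-complete $\Lambda[t]$-modules, so they are modules over the completion $\Lambda_O$. The module $\Lambda$ is perfect over $\Lambda[t]$, and $M^\bullet$ is cartesian over the conerve \eqref{eq:conerve}. Remark \ref{rmk:conerve} therefore gives
\begin{equation}
\Lambda\otimes_{\Lambda[t]}\hat x(M)\simeq\Tot(\Lambda\otimes_{\Lambda[t]}M^\bullet)\simeq M^0=x(M).
\end{equation}
A complete module with perfect reduction has finitely generated homotopy groups over $O$, by Nakayama's lemma for complete modules. So $\hat x(M)$ is perfect by (E1). The unit and product maps of $\hat x$ are maps of perfect $\Lambda_O$-modules which become equivalences modulo $(t)$, so they are equivalences. Extending $\hat x$ by filtered colimits gives a point which satisfies (1).

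Finally take $M=B$, which is compact by Lemma \ref{lem:compact}. Then $\pi_*M^\bullet$ is the cochain complex of $\mathbb{G}_e$ with coefficients in the functions on $\mathbb{G}$, on which it acts by translation. Since $\mathbb{G}$ is a disjoint union of $m$ cosets of $\mathbb{G}_e$, the cohomology is $k^m[u^{\pm1}]$, in filtration zero. So $\hat x(B)$ is a product of $m$ even algebras with $\pi_0=k$. The $t_i$ vanish in each factor, so each factor receives an equivalence from $\Lambda_O/(t_1,\dots,t_d)$. This proves (2).
\end{proof}

\subsection{Algebraization}\label{sec:algebraization}

We now keep only the part of a point which is visible in the homotopy category.

\begin{definition}\hfill
\begin{itemize}
\item A \emph{homotopy point} over $S$ is a homotopy algebra $B$ in $\D_S$ whose underlying object is compact, and such that the lax symmetric monoidal functor
\begin{equation}
F_B=\Gamma(B\otimes-):h\D\to h\Mod_{\Lambda_S}
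\end{equation}
is symmetric monoidal.
\item A \emph{homotopy chart} over $P$ consists of a smooth $P$-algebra $S$, a homotopy point $B$ over $S$, and an idempotent $e\in\pi_0T$, where $T=\Gamma(B\otimes_PB)$. We require that the multiplication $\mu:T\to\Gamma(B)=\Lambda_S$ induce an equivalence $T[e^{-1}]\simeq\Lambda_S$.
\end{itemize}
\end{definition}

\begin{remark}\label{rmk:finite}
The product map of $F_B$ underlies a natural transformation between functors which preserve colimits in each variable. So $B$ is a homotopy point exactly when the two maps
\begin{equation}
\Lambda_S\to F_B(\one),\qquad F_B(E)\otimes_SF_B(E)\to F_B(E\otimes E)
\end{equation}
are equivalences. These are maps of perfect modules by Lemma \ref{lem:compact}. Similarly, $T$ and $\Lambda_S$ are perfect over $\Lambda_{S\otimes_PS}$. Hence homotopy points and homotopy charts are stable under base change, and can be spread out as in Notation \ref{not:limit}. If $x$ is a point over $\Lambda_S$, then $B_x$ is a homotopy point and $F_{B_x}=x$.
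\end{remark}

\begin{lemma}\label{lem:rigidify}
Let $(S,B,e)$ be a homotopy chart over $k$. The homotopy algebra $A$ in $\D$ underlying $B$ is separable, and it lifts to a chart.
\end{lemma}

\begin{proof}
Write $F=F_B$, so that $T=F(A)$. For compact $M$, we have
\begin{equation}
\Gamma(A\otimes A\otimes M)=F(A\otimes M)\simeq T\otimes_SF(M),
\end{equation}
where $S$ acts on $T$ through the first factor. Under this equivalence, $e$ acts through $T$, and the multiplication of $A$ induces $\mu\otimes\id$. So the multiplication $(A\otimes A)[e^{-1}]\to A$ becomes an equivalence after applying $\Gamma(-\otimes M)$. As $M$ is arbitrary, it is an equivalence. Thus $A$ is a direct factor of the homotopy algebra $A\otimes A$, and is separable. By Theorem \ref{thm:ramzi}, it lifts to a commutative algebra. By (E2), the commutative algebra $\Gamma(A)$ is equivalent to $\Lambda_S$.

It remains to show that $A$ is total. Let $N$ be an $A$-module with $\Gamma(N)=0$. The action map identifies $(A\otimes N)[e^{-1}]$ with $N$. The object $F(N)$ is a $T$-module in $h\Mod_{\Lambda_S}$, and the equivalence $F(N\otimes M)\simeq F(N)\otimes_SF(M)$ is $T$-linear. Hence
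\begin{equation}
\Gamma(N\otimes M)\simeq F(N\otimes M)[e^{-1}]\simeq F(N)[e^{-1}]\otimes_SF(M)
\end{equation}
for all compact $M$. Taking $M=\one$ gives $F(N)[e^{-1}]=0$. Then $\Gamma(N\otimes M)=0$ for all compact $M$, and so $N=0$.
\end{proof}

\begin{proposition}\label{prop:rational}
Let $x$ be a point over $\Lambda$. There is a homotopy chart $(S,B,e)$ over $k$ with $x(B)\neq0$.
\end{proposition}

\begin{proof}
Let $d,m,O$ and $\hat x$ be as in Proposition \ref{prop:formal}, and write $k[t]=k[t_1,\dots,t_d]$. For a $k[t]$-algebra $S$, let $\Phi(S)$ be the set of isomorphism classes of pairs consisting of a homotopy point $B$ over $S$ and an isomorphism
\begin{equation}\label{eq:transverse}
F_B(B_x)\cong(\Lambda_S\otimes_{k[t]}k)^m
\end{equation}
of homotopy algebras over $\Lambda_S$. Both sides are perfect. By Remark \ref{rmk:finite}, $\Phi$ is a functor which commutes with filtered colimits. The algebra $B_{\hat x}$ defines an element of $\Phi(O)$, and $B_{\hat x}\otimes_Ok\simeq B_x$.

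Artin's approximation theorem \cite[Theorem 1.12]{Artin} states that, for such a functor, every element of $\Phi(O)$ agrees modulo $(t)$ with an element defined on an \'etale neighborhood of the origin. We obtain an \'etale $k[t]$-algebra $S$ with a $k$-point $p$ above the origin, and a homotopy point $B$ over $S$. It satisfies \eqref{eq:transverse}, and its fiber at $p$ is isomorphic to $B_x$ as a homotopy algebra. Localizing $S$, we may assume that $p$ is the only point above the origin. Then
\begin{equation}
x(B)=\Gamma(B\otimes B_x)\cong\Lambda^m\neq0.
\end{equation}

Consider $T=\Gamma(B\otimes B)$ as a homotopy algebra over $\Lambda_S$ through the second factor. It is perfect over $\Lambda_{S\otimes_kS}$, and its fiber at $p$ is the separable algebra $\Lambda^m$. Let $W\subset\Spec\pi_0T$ be the open set where $\pi_1T$ vanishes and $\pi_0T$ is \'etale over $S$. By Lemma \ref{lem:etale}, $W$ contains all points above $p$.

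The multiplication $\mu$ defines a section $\sigma$ of $\Spec\pi_0T\to\Spec S$. Replace $\Spec S$ by an affine neighborhood of $p$ inside $\sigma^{-1}(W)$. This localizes $T$, and does not change $x(B)$. Now $\sigma$ is a closed immersion because it is a section of an affine morphism. It is an open immersion because it is a section of the \'etale morphism $W\to\Spec S$. Its image is therefore cut out by an idempotent $e\in\pi_0T$. Since $\pi_1T$ vanishes on $W$, the map $T[e^{-1}]\to\Lambda_S$ is an equivalence.
\end{proof}

\begin{proposition}\label{prop:geometric}
For every geometric point $x$ there is a chart $A$ with $x(A)\neq0$.
\end{proposition}

\begin{proof}
Let $x$ be defined over $\Lambda_K$, and let $x_K:\D_K\to\Mod_{\Lambda_K}$ be its $K$-linear extension. Proposition \ref{prop:rational}, applied over the ground field $K$, gives a homotopy chart over $K$ on which $x_K$ is nonzero. The field $K$ is the filtered union of its smooth $k$-subalgebras. So this homotopy chart spreads out to a homotopy chart $(S,B,e)$ over a smooth subalgebra $P\subset K$.

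Consider the homotopy algebra $x(B)$. It is perfect over $\Lambda_{K\otimes_kS}$, and we regard it as an algebra over the smooth $K$-algebra $K\otimes_kP$. A closed point of $\Spec(K\otimes_kP)$ is a $k$-algebra map $q:P\to K$. The fiber of $x(B)$ at $q$ is $x_K(B_q)$, where $B_q=B\otimes_{P,q}K$. This fiber is separable by Lemma \ref{lem:rigidify}, applied over $K$. It is nonzero when $q$ is the inclusion.

By Lemma \ref{lem:etale}, $x(B)$ is even and $\pi_0x(B)$ is a nonzero \'etale algebra over $K\otimes_kP$. Its spectrum has nonempty open image in $\Spec(K\otimes_kP)$. The $k$-points of $P$ are dense in this scheme, so there is a map $q:P\to k$ with $x(B\otimes_{P,q}k)\neq0$. The fiber of $(S,B,e)$ at $q$ is a homotopy chart over $k$, and Lemma \ref{lem:rigidify} lifts it to the required chart.
\end{proof}

\begin{theorem}\label{thm:atlas}
Every saturated tensor category has an atlas.
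\end{theorem}

\begin{proof}
By Lemma \ref{lem:compact}, every chart underlies a compact object of $\D_S$ for a smooth $k$-algebra $S$. In particular, the equivalence classes of charts form a set. By Proposition \ref{prop:geometric}, this set satisfies the hypothesis of Proposition \ref{prop:finitecover}. So finitely many charts form a faithful family, and their product is an atlas.
\end{proof}

\begin{thebibliography}{MNN17}

\bibitem[Art69]{Artin} M. Artin. Algebraic approximation of structures over complete local rings. \emph{Publ. Math. IH\'ES} 36 (1969).

\bibitem[Bal11]{Balmer} P. Balmer. Separability and triangulated categories. \emph{Adv. Math.} 226 (2011).

\bibitem[BH17]{BH} B. Bhatt and D. Halpern-Leistner. Tannaka duality revisited. \emph{Adv. Math.} 316 (2017).

\bibitem[BLS16]{BLS} D. Bergh, V. Lunts and O. Schn\"urer. Geometricity for derived categories of algebraic stacks. \emph{Selecta Math.} 22 (2016).

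\bibitem[BSY22]{BSY} R. Burklund, T. Schlank and A. Yuan. The chromatic Nullstellensatz. arXiv:2207.09929.

\bibitem[BV26]{BV} P. Bustillo Vazquez. Fully-dualizable and invertible $\mathcal{E}_n$-algebras. arXiv:2603.05688.

\bibitem[Del02]{Deligne} P. Deligne. Cat\'egories tensorielles. \emph{Mosc. Math. J.} 2 (2002).

\bibitem[DM69]{DM} P. Deligne and D. Mumford. The irreducibility of the space of curves of given genus. \emph{Publ. Math. IH\'ES} 36 (1969).

\bibitem[DR89]{DR} S. Doplicher and J. Roberts. A new duality theory for compact groups. \emph{Invent. Math.} 98 (1989).

\bibitem[Fre17]{Fresse} B. Fresse. \emph{Homotopy of operads and Grothendieck--Teichm\"uller groups}. Math. Surveys Monogr. 217, AMS, 2017.

\bibitem[FW20]{FW} B. Fresse and T. Willwacher. The intrinsic formality of $E_n$-operads. \emph{J. Eur. Math. Soc.} 22 (2020).

\bibitem[Iwa18]{Iwanari} I. Iwanari. Tannaka duality and stable infinity-categories. \emph{J. Topol.} 11 (2018).

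\bibitem[JF22]{JF} T. Johnson-Freyd. On the classification of topological orders. \emph{Comm. Math. Phys.} 393 (2022).

\bibitem[Kon14]{Kong} L. Kong. Anyon condensation and tensor categories. \emph{Nuclear Phys. B} 886 (2014).

\bibitem[Kos77]{Kostant} B. Kostant. Graded manifolds, graded Lie theory, and prequantization. In Lecture Notes in Math. 570, Springer, 1977.

\bibitem[LKW18]{LKW} T. Lan, L. Kong and X.-G. Wen. Classification of $(3+1)$D bosonic topological orders: the case when pointlike excitations are all bosons. \emph{Phys. Rev. X} 8 (2018).

\bibitem[Lur17]{HA} J. Lurie. \emph{Higher Algebra}. 2017.

\bibitem[Lur18]{SAG} J. Lurie. \emph{Spectral Algebraic Geometry}. 2018.

\bibitem[Mat17]{Mathew} A. Mathew. Residue fields for a class of rational $E_\infty$-rings and applications. \emph{J. Pure Appl. Algebra} 221 (2017).

\bibitem[MM15]{MM} A. Mathew and L. Meier. Affineness and chromatic homotopy theory. \emph{J. Topol.} 8 (2015).

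\bibitem[MNN17]{MNN} A. Mathew, N. Naumann and J. Noel. Nilpotence and descent in equivariant stable homotopy theory. \emph{Adv. Math.} 305 (2017).

\bibitem[Nee18]{Neeman} A. Neeman. Separable monoids in $D_{qc}(X)$. \emph{J. Reine Angew. Math.} 738 (2018).

\bibitem[Ost20]{Ostrik} V. Ostrik. On symmetric fusion categories in positive characteristic. \emph{Selecta Math.} 26 (2020).

\bibitem[Ram23]{Ramzi} M. Ramzi. Separability in homotopical algebra. arXiv:2305.17236.

\bibitem[SSS26]{SSS} C. Scheimbauer, P. Steffens and W. Stewart. On dualizability and invertibility in the higher Morita category. arXiv:2607.16953.

\bibitem[Sto25]{Stockall} D. Stockall. Large condensation in enriched $\infty$-categories. arXiv preprint, June 2025.

\bibitem[To\"e14]{Toen} B. To\"en. Derived algebraic geometry and deformation quantization. In \emph{Proceedings of the ICM}, Seoul, 2014.

\bibitem[TV07]{TV07} B. To\"en and M. Vaqui\'e. Moduli of objects in dg-categories. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 40 (2007).

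\bibitem[TV08]{TV08} B. To\"en and M. Vaqui\'e. Alg\'ebrisation des vari\'et\'es analytiques complexes et cat\'egories d\'eriv\'ees. \emph{Math. Ann.} 342 (2008).

\end{thebibliography}

\end{document}
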